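# The Number of Comparisons Used by Quantum Tests for Distinctness: A Time–Space Tradeoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fastest quantum algorithms for deciding whether $n$ keys are distinct keep a large table in memory, and the known ones that use little memory make about $n$ comparisons. We show that this is unavoidable. Every quantum algorithm that solves the problem with $T$ comparisons and $S$ qubits has $T^2S\ge n^{2-o(1)}$. The exponent is optimal for all $S\le n^{2/3}$. The proof takes uniformly distributed keys and charges each comparison to the short intervals that contain both of its keys, as in the analysis of the bit complexity of Quicksort.

## 1. Introduction and summary

Quantum algorithms for element distinctness are of two kinds. Those of the first kind store almost nothing: a Grover search through all pairs of keys uses $O(n)$ comparisons and $O(\log n)$ qubits. Those of the second kind maintain a sorted table. Up to logarithmic factors, the algorithm of Buhrman et al. [6] uses $n^{3/4}$ comparisons and $n^{1/2}$ qubits, and the quantum walk of Ambainis [3] uses $n^{2/3}$ of each. By varying the size of the table one obtains, again up to logarithmic factors, $T$ comparisons and $S$ qubits with $T^2S=n^2$, for any $S\le n^{2/3}$.

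In this paper we take up a question raised by Buhrman et al. [6] and Klauck [9]: is this tradeoff optimal? To our knowledge, the best lower bound until now has been $T=\Omega(n^{2/3})$, due to Aaronson and Shi [2]. That bound takes no account of memory, and it leaves open the possibility that $O(\log n)$ qubits suffice to attain it. (Related work is discussed in Remark 1.4.)

More precisely, we consider algorithms that reach the keys $X_1,\dots,X_n$ only through three-way comparisons, made in superposition. Between comparisons they may do anything to their $S$ qubits, including measuring and resetting them. Section 2 gives the details. We write $\ln$ and $\lg$ for the natural and binary logarithms.

**Theorem 1.1.** *Suppose that a quantum algorithm with $T$ comparisons and $S$ qubits decides, with error probability at most $1/3$ on every input, whether $n$ keys are distinct. Then*
$$
T^2S=\Omega\bigl(n^2\,2^{-27\sqrt{\lg n}}\bigr).
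$$

**Corollary 1.2.** *For $0<\alpha\le 2/3$, the least number of comparisons needed with $n^{\alpha}$ qubits is $n^{1-\alpha/2+o(1)}$. With $n^{o(1)}$ qubits, $n^{1-o(1)}$ comparisons are needed.*

The upper bound in the corollary is that of [3], with the table kept as a sorted list of indices.

Our starting point is the analysis by Fill and Janson [7] of the bit comparisons made by Quicksort. They take independent uniform keys and write the work done at a given resolution as a sum, over disjoint intervals, of the comparisons made inside each interval. They Poissonize so that the intervals can be handled separately, and they proceed one scale at a time. Their exact formulas rest on the fact that the algorithm sees only the ranks of the keys, which are independent of the order statistics.

We follow the same plan. A quantum algorithm has no definite list of comparisons, so in place of counting those inside an interval we measure how the final state changes when they are all turned into ties. Because only ranks are visible, the mean square of this change is a polynomial in the width of the intervals. We use this to pass from wide intervals to narrow ones, until an interval rarely holds more than two keys. At that scale a correct algorithm must react to every occupied pair, and the theorem follows.

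In Section 2 we review the model. In Section 3 we introduce a Poissonized family of intervals and establish the polynomial dependence on their width. In Section 4 we show that lengthening a computation by a factor $r$ is offset by thinning the intervals by a factor of order $r^2$. Section 5 combines these facts into a step from one scale to the next, and Section 6 iterates the step. Two facts from complex analysis are proved in the appendix.

**Remark 1.3.** We determine the exponent of the tradeoff, but we do not prove the literal bound $T^2S=\Omega(n^2)$. A loss of the same form appears in Yao's classical theorem, quoted below. We also prove nothing about algorithms that read the values of the keys, for which see [1] and [8].

**Remark 1.4.** The closest earlier results, and the ideas we borrow from them, are as follows.

- For classical comparison algorithms, Borodin et al. [5] proved a bound of order $n^{3/2}$ on $TS$, up to logarithmic factors, and Yao [13] proved $TS\ge n^{2-O(1/\sqrt{\log n})}$. Our induction over a geometric sequence of block lengths is modelled on Yao's. His argument counts pairs along a single computation path, which is not available here.
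- Quantum tradeoffs are known for problems with many outputs, such as sorting [9, 10] and finding many collisions [8]. From this line of work comes the device of paying a factor $2^S$ to forget the state in which a block of the computation begins.
- Recent work of Magniez and Zur [12], as we understand it, gives tight tradeoffs for value-reading algorithms that treat the key values as interchangeable labels. We make no symmetry assumption on the algorithm.
- The use of low degree goes back to Beals et al. [4], and extrapolation in a parameter of the input distribution to [2] and Zhandry [14]. The auxiliary register of Section 4 is akin to Zhandry's compressed oracle [15].

## 2. Review: quantum comparison algorithms

The work space $H$ has dimension at most $2^S$. It is an orthogonal sum of subspaces $H_e$, indexed by pairs $e=(i,j)$ of key indices. A *comparison* is the unitary $O_X$ that acts on $H_e$ as one of three fixed unitaries, according as $X_i<X_j$, $X_i=X_j$ or $X_i>X_j$. The usual oracle, which adds the outcome into an answer register, has this form.

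Between comparisons the algorithm applies arbitrary quantum channels to $H$. These may depend on $n$ and on the time, but not on $X$. The algorithm ends with a measurement. Everything it retains, classical or quantum, counts toward $S$.

We represent each channel by an isometry $J_\tau:H\to H\otimes\mathcal E_\tau$, where the environment $\mathcal E_\tau$ is never touched again. A *circuit of length $t$* is an isometry
$$
V(X)=J_tO_X\cdots J_1O_XJ_0 ,
$$
where $J_0$ maps an *input space* of dimension $d\le2^S$ into $H\otimes\mathcal E_0$. Identity operators on earlier environments are suppressed. Cutting a circuit into consecutive blocks gives $V=V_k\cdots V_1$, where each $V_i$ is a circuit and those after the first have input space $H$.

Resolving every comparison according to its pair and its outcome gives
$$
V(X)=\sum_\omega\chi_\omega(X)K_\omega. \tag{2.1}
$$
Here $\omega$ runs over lists of $t$ pairs with $t$ outcomes, $\chi_\omega(X)$ is the indicator that all these outcomes hold for $X$, and the operators $K_\omega$ do not depend on $X$.

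The algorithm itself is a circuit with $d=1$. We may lengthen it at will, by moving its final state into the environment and making further comparisons on a dummy state. If it is correct, and the keys of $X$ are distinct while those of $X'$ are not, then
$$
\|V(X)-V(X')\|\ge 1/3. \tag{2.2}
$$
Indeed, some event has probabilities differing by at least $1/3$ in the two final states, and the trace distance between pure states is at most their Euclidean distance.

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. On a $d$-dimensional input space, $\|K\|^2\le\|K\|_2^2\le d\|K\|^2$. The factor $d$ is the only way in which the space bound will enter.

## 3. Poissonized windows for uniform keys

From now on the keys are independent and uniform on $(0,1)$. A *window* is an interval $[z,z+\delta)\subseteq[0,1]$. For a family $B$ of disjoint windows, let $X^B$ be the input obtained by moving every key in a window of $B$ to the left endpoint of that window. (For a dyadic interval, this discards the low-order bits.) Comparisons of two keys in the same window become ties, and no other comparison changes.

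Fix a circuit $V$ of length $t$. For a family $A$ of disjoint windows, put
$$
\Delta_A:=\sum_{B\subseteq A}(-1)^{|A\setminus B|}V(X^B),\qquad\text{so that}\qquad V(X^B)=\sum_{A\subseteq B}\Delta_A .
$$
The term $\omega$ of (2.1) contributes nothing to $\Delta_A$ unless

$(*)$ each window of $A$ contains both keys of some pair $(i,j)$, $i\ne j$, listed in $\omega$.

In particular, $\Delta_A=0$ when $|A|>t$. For a finite family $\Pi$ of disjoint windows, define
$$
F_m(\Pi):=\sum_{A\subseteq\Pi,\ |A|=m}\Delta_A,\qquad Q(\Pi):=\sum_{m=0}^{t}36^m\,\|F_m(\Pi)\|_2^2 .
$$
One may think of $\ln Q(\Pi)$ as a substitute for the number of windows in which the circuit makes a comparison. Let $\Pi_p$ denote the random subfamily that retains each window of $\Pi$ independently with probability $p$. We begin with a crude bound, which will serve for short circuits.

**Lemma 3.1.** *For all $X$ and $\Pi$ we have $Q(\Pi)\le\frac43\,d\cdot51^{2t}$.*

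*Proof.* The polynomial $g(z):=\sum_mz^mF_m(\Pi)$ has degree at most $t$. For $0\le z\le1$ it is the mean of $V(X^{\Pi_z})$ over the thinning, so $\|g(z)\|\le1$. Lemma A.1, with $w=2z-1$, gives $\|g(z)\|\le51^t$ for $|z|=12$. By Cauchy's estimate, $\|F_m(\Pi)\|\le51^t12^{-m}$. Now sum over $m$. ∎

We need random families of disjoint windows whose width can vary continuously. Let $0<3\lambda\le\delta\le1$. Take a Poisson process of rate $1/\delta$ on the line, independent of the keys. Keep each point $z\in[0,1-\delta]$ for which $(z,z+\delta)$ contains no point of the process, and then retain the kept points independently with probability $e\lambda/\delta$. (This is a one-sided form of Matérn's hard-core construction.) Let $\Pi(\delta,\lambda)$ consist of the windows $[z,z+\delta)$ at the retained points. These windows are disjoint, and $\Pi(\delta,\lambda)_p$ has the law of $\Pi(\delta,p\lambda)$.

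The Mecke equation [11, Theorem 4.4] says that a Poisson process $\eta$ of rate $\rho$ satisfies
$$
\mathbf E\sum h(z_1,\dots,z_\ell,\eta)=\rho^\ell\int\mathbf E\,h(z_1,\dots,z_\ell,\eta\cup\{z_1,\dots,z_\ell\})\,dz,
$$
where the sum is over $\ell$-tuples of distinct points of $\eta$. In our case, $\ell$ disjoint windows are free of Poisson points with probability $e^{-\ell}$. Hence, summing over $\ell$-tuples of distinct windows of $\Pi(\delta,\lambda)$,
$$
\mathbf E\sum h(I_1,\dots,I_\ell)=\Bigl(\frac{\lambda}{\delta^2}\Bigr)^{\ell}\int h(I_1,\dots,I_\ell)\,dz_1\cdots dz_\ell, \tag{3.1}
$$
where the integral is over all placements of $\ell$ disjoint windows $I_a=[z_a,z_a+\delta)$ in $[0,1]$.

With this normalization, two given keys share a window with probability about $\lambda$ whenever $\delta$ is small. The next lemma is the one place where it matters that the algorithm sees only the order of the keys.

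**Lemma 3.2.** *Fix $m\ge1$ and $\lambda$. On the range $3\lambda\le\delta\le1/(2m)$, the function*
$$
\delta\mapsto\mathbf E\,\|F_m(\Pi(\delta,\lambda))\|_2^2
$$
*agrees with a polynomial of degree at most $4t$. The expectation is over both keys and windows.*

*Proof.* Expand $\|F_m\|_2^2=\sum_{A,A'}\operatorname{tr}(\Delta_A^*\Delta_{A'})$ and group the terms by $\ell:=|A\cup A'|\le2m$. By (3.1), our function is a linear combination, with coefficients free of $\delta$, of quantities
$$
\delta^{-2\ell}\int\mathbf E\operatorname{tr}(\Delta_A^*\Delta_{A'})\,dz_1\cdots dz_\ell . \tag{3.2}
$$
Here $A$ and $A'$ are specified subfamilies of $I_1,\dots,I_\ell$ whose union is the whole family.

Insert (2.1) in both factors. A term $(\omega,\omega')$ mentions $\kappa\le4t$ keys. Its value is determined by the *pattern* of these keys and the windows, meaning their left-to-right order together with a record of which keys lie in which window.

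Consider a pattern with $\nu_a$ keys in $I_a$, and let $\nu:=\sum_a\nu_a$. The $\ell+1$ gaps between the windows have total length $1-\ell\delta\ge0$. By Dirichlet's integral, the set of key values and window positions giving this pattern has volume
$$
\frac{\delta^{\nu}}{\nu_1!\cdots\nu_\ell!}\cdot\frac{(1-\ell\delta)^{\kappa-\nu+\ell}}{(\kappa-\nu+\ell)!}.
$$
By $(*)$, only patterns with every $\nu_a\ge2$ contribute. For these the volume is divisible by $\delta^{2\ell}$, and the quotient has degree $\kappa-\ell\le4t$. Thus (3.2) is a polynomial of degree at most $4t$. ∎

## 4. Thinning the windows

Throughout this section $X$ and $\Pi$ are fixed, and expectations refer only to thinning. For $A\subseteq\Pi$, let
$$
F_{A,j}:=\sum_{B\subseteq\Pi\setminus A,\ |B|=j}\Delta_{A\cup B},\qquad G_A(z):=\sum_{j\ge0}z^jF_{A,j}.
$$
Let $\xi_I$ be the indicator that $I\in\Pi_p$. Writing $\xi_I=p+(\xi_I-p)$ gives
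$$
F_m(\Pi_p)=\sum_{|A|\le m}p^{m-|A|}F_{A,m-|A|}\prod_{I\in A}(\xi_I-p).
$$
The products on the right are orthogonal, so
$$
\mathbf E\,\|F_m(\Pi_p)\|_2^2=\sum_{|A|\le m}[p(1-p)]^{|A|}\,p^{2(m-|A|)}\,\|F_{A,m-|A|}\|_2^2. \tag{4.1}
$$
In particular,
$$
q(V):=\mathbf E\,Q(\Pi_{1/2})=\sum_{A,j}9^{|A|+j}\|F_{A,j}\|_2^2\ \ge\ 1. \tag{4.2}
$$

### 4.1. A single block

The operators $F_m$ behave awkwardly when circuits are composed, so we encode them in an operator that is multiplicative. This is a device of the analysis and is not available to the algorithm.

Attach one qubit to each window of $\Pi$. The basis vectors $|B\rangle$ of this register are indexed by the subsets $B\subseteq\Pi$, and we call $|B|$ the *level*. For complex $\varphi$, let $s:=\sin\varphi$ and $c:=\cos\varphi$, and put
$$
P:=\begin{pmatrix}s^2&sc\\ sc&c^2\end{pmatrix}=s^2\cdot1+R,\qquad R:=\begin{pmatrix}0&sc\\ sc&\cos2\varphi\end{pmatrix}.
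$$
Let $P_I$ and $R_I$ act on the qubit of window $I$, and define
$$
W_V(\varphi):=\sum_{B\subseteq\Pi}V(X^B)\otimes\prod_{I\in B}P_I\prod_{I\in\Pi\setminus B}(1-P_I).
$$
Since $P^2=P$ for every $\varphi$, we have
$$
W_{V_k\cdots V_1}(\varphi)=W_{V_k}(\varphi)\cdots W_{V_1}(\varphi). \tag{4.3}
$$
For real $\varphi$, the matrix $P$ is an orthogonal projection, and so $W_V(\varphi)$ is an isometry. Substituting $V(X^B)=\sum_{A\subseteq B}\Delta_A$ and then $P=s^2+R$, we find
$$
W_V(\varphi)=\sum_A\Delta_A\otimes\prod_{I\in A}P_I=\sum_AG_A(s^2)\otimes\prod_{I\in A}R_I. \tag{4.4}
$$
Let $W_V^{m',m}(\varphi)$ be the part of $W_V(\varphi)$ that maps level $m$ to level $m'$.

**Lemma 4.1.** *If $0<\sigma\le1/2$ and $|\varphi|\le\sigma$, then*
$$
\|W_V^{m',m}(\varphi)\|\le\Bigl(\frac{|\varphi|}{\sigma}\Bigr)^{|m'-m|}\bigl(2^{m+m'+1}q(V)\bigr)^{3\sigma/2}.
$$

*Proof.* The upper left entry of $R$ is zero. Therefore (4.4) gives
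$$
\langle B'|W_V(\varphi)|B\rangle=\sum_{C\subseteq B\cap B'}\Gamma(B'\setminus C,\,B\setminus C), \tag{4.5}
$$
where
$$
\Gamma(U',U):=(sc)^{|U\triangle U'|}(\cos2\varphi)^{|U\cap U'|}\,G_{U\cup U'}(s^2).
$$
Every term of (4.5) is divisible by $s^{|B\triangle B'|}$. So $W_V^{m',m}$ has a zero of order at least $|m'-m|$ at the origin.

Now let $|\varphi|\le1/2$. Then $|s|\le1$, $|sc|\le1$ and $|\cos2\varphi|^2\le\cosh^21<3$. A given set $A$ equals $U\cup U'$ for $3^{|A|}$ pairs $(U,U')$. By the Cauchy–Schwarz inequality, $\|G_A(s^2)\|^2\le\frac98\sum_j9^j\|F_{A,j}\|_2^2$. Hence, by (4.2),
$$
\sum_{U,U'}\|\Gamma(U',U)\|^2\le\sum_A9^{|A|}\|G_A(s^2)\|^2\le2q(V).
$$

Let $x=\sum x_B\otimes|B\rangle$ and $y=\sum y_{B'}\otimes|B'\rangle$ be unit vectors at levels $m$ and $m'$. Using (4.5) and the Cauchy–Schwarz inequality, first in $(U,U')$ and then in $C$, we obtain
$$
\begin{aligned}
|\langle y,W_V(\varphi)x\rangle|
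&\le\sqrt{2q(V)}\,\sum_C\Bigl(\sum_{B'\supseteq C}\|y_{B'}\|^2\Bigr)^{1/2}\Bigl(\sum_{B\supseteq C}\|x_B\|^2\Bigr)^{1/2}\\
&\le\sqrt{2q(V)}\;2^{m'/2}\,2^{m/2}.
\end{aligned}
$$
Thus $\|W_V^{m',m}\|$ is at most $(2^{m+m'+1}q(V))^{1/2}$ on the disc $|\varphi|\le1/2$, and at most $1$ on its real diameter. Lemma A.2 completes the proof. ∎

These norms are unchanged by tensoring with the identity on an environment. So the lemma applies to a block in the middle of a computation, whatever state the block receives.

### 4.2. Several blocks

A Grover search that runs $r$ times longer can detect an event $r^2$ times rarer. The next proposition is a converse, valid for any circuit.

**Proposition 4.2.** *Let $V=V_k\cdots V_1$ have input dimension $d$, let $1\le k\le r$, and let $p\le10^{-6}r^{-2}$. Then, for every $m$, the operators $F_m$ of $V$ satisfy*
$$
\mathbf E\,\|F_m(\Pi_p)\|_2^2\le M\cdot300^{-m},\qquad\text{where }M:=d\,4^k\Bigl(2\sum_{i=1}^kq(V_i)\Bigr)^{k/(2r)}.
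$$

*Proof.* Write $q:=\sum_iq(V_i)$. Take $\sigma:=1/(6r)$ and $|\varphi|\le\sigma/5$. By (4.3), the operator $W_V^{\ell,0}$ is the sum, over sequences $0=m_0,m_1,\dots,m_k=\ell$, of the products
$$
W_{V_k}^{m_k,m_{k-1}}\cdots W_{V_1}^{m_1,m_0}.
$$
Let $v:=\sum_i|m_i-m_{i-1}|$, and note that every $m_i\le v$. By Lemma 4.1, such a product has norm at most
$$
5^{-v}\bigl(2^{2v+1}q\bigr)^{k/(4r)}\le(\sqrt2/5)^v(2q)^{k/(4r)}\le3^{-v}(2q)^{k/(4r)}.
$$
Since $\sum_{j\in\mathbb Z}3^{-|j|}=2$, we conclude that
$$
\|W_V^{\ell,0}(\varphi)\|\le2^k(2q)^{k/(4r)}\qquad\text{for }|\varphi|\le1/(30r).
$$

By (4.5), $\langle A|W_V(\varphi)|\emptyset\rangle=(sc)^{|A|}G_A(s^2)$. Summing over an orthonormal basis of the input space, we get
$$
|sc|^{2\ell}\sum_{|A|=\ell}\|G_A(s^2)\|_2^2\le M .
$$
Let $\zeta:=1/(1000r^2)$. Every $z$ with $|z|=\zeta$ equals $\sin^2\varphi$ for some $\varphi$ with $|\varphi|\le\arcsin\sqrt\zeta\le1/(30r)$, and then $|sc|^2=|z(1-z)|\ge\zeta/2$. Parseval's identity on this circle gives
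$$
\sum_{|A|=\ell}\|F_{A,j}\|_2^2\le M\,(2/\zeta)^{\ell}\,\zeta^{-2j}.
$$
Finally, $p/\zeta\le10^{-3}$, so (4.1) is at most
$$
M\sum_{\ell=0}^m(2\cdot10^{-3})^{\ell}(10^{-6})^{m-\ell}\le M\cdot300^{-m}.\qquad∎
$$

## 5. From one scale to the next

We now restore the randomness of the keys and windows. For $0<\lambda\le1/6$, define
$$
\Psi(V,\lambda):=\sup_{6\lambda\le\delta\le1}\mathbf E\,Q(\Pi(\delta,\lambda)),
$$
where $Q$ is computed for the circuit $V$. Thinning reduces $\lambda$ but leaves $\delta$ alone. To bound $\Psi$ at a smaller $\lambda$ we must also reach narrower windows, and for this we use Lemma 3.2.

**Proposition 5.1.** *Let $V=V_k\cdots V_1$ have length $t\ge1$ and input dimension $d$. Suppose that $1\le k\le r$ and $24t\lambda\le1$, and let $\lambda':=10^{-6}r^{-2}\lambda$. Then*
$$
\Psi(V,\lambda')\le2d\,4^k\,e^{384t^2\lambda}\Bigl(2\sum_{i=1}^k\Psi(V_i,\lambda)\Bigr)^{k/(2r)}.
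$$

*Proof.* Put
$$
u_m(\delta):=\mathbf E\,\|F_m(\Pi(\delta,\lambda'))\|_2^2,\qquad \bar M:=d\,4^k\Bigl(2\sum_i\Psi(V_i,\lambda)\Bigr)^{k/(2r)}.
$$

(a) Suppose first that $6\lambda\le\delta\le1$. Condition on the keys and on $\Pi:=\Pi(\delta,2\lambda)$, and apply Proposition 4.2 with $p:=\lambda'/(2\lambda)$. The families $\Pi_p$ and $\Pi_{1/2}$ have the laws of $\Pi(\delta,\lambda')$ and $\Pi(\delta,\lambda)$, respectively. In particular, $\mathbf E\,q(V_i)\le\Psi(V_i,\lambda)$. Since $k/(2r)\le1$, Jensen's inequality gives
$$
u_m(\delta)\le\bar M\cdot300^{-m}. \tag{5.1}
$$

(b) Now suppose that $6\lambda'\le\delta\le6\lambda$. The function $u_0$ is constant, so let $1\le m\le t$. Then $1/(2m)\ge12\lambda$. By Lemma 3.2, $u_m$ agrees with a single polynomial of degree at most $4t$ on $[6\lambda',1/(2m)]$. By (5.1), this polynomial lies between $0$ and $\bar M\cdot300^{-m}$ on $[6\lambda,1/(2m)]$.

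Map the latter interval affinely onto $[-1,1]$. The image of $\delta$ has absolute value at most
$$
1+\frac{12\lambda}{1/(2m)-6\lambda}\le1+48m\lambda .
$$
Lemma A.1 now gives
$$
u_m(\delta)\le\bar M\cdot300^{-m}\exp\bigl(4t\sqrt{96m\lambda}\bigr)\le\bar M\cdot300^{-m}\exp\bigl(m+384t^2\lambda\bigr),
$$
where the last step is the inequality of arithmetic and geometric means.

This last bound therefore holds for all $m$ and all $\delta\in[6\lambda',1]$. Multiply it by $36^m$ and sum, using $\sum_m(36e/300)^m<2$. ∎

## 6. The tradeoff

We apply Proposition 5.1 in two stages. In the first the blocks grow longer while the bound on $\Psi$ stays fixed. In the second the circuit is the whole algorithm, and the bound falls to a constant.

*Proof of Theorem 1.1.* We may assume that $n$ is large and that $1\le T\le n$. Set
$$
r:=\bigl\lceil2^{\sqrt{\lg n}}\bigr\rceil,\qquad b:=\min(S+r,\,T),\qquad t_j:=br^j,\qquad\lambda_j:=\frac{(10^6r^2)^{-j}}{384\,r^2b}.
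$$
Let $L$ and $L'$ be the least nonnegative integers with $t_L\ge T$ and $r^{L'}\ge b$. Lengthen the algorithm to a circuit $V$ of length $t_L$ with $d=1$.

Our first aim is to show that
$$
\Psi(V,\lambda_L)\le e^{9b}. \tag{6.1}
$$
If $b=T$, then $L=0$ and (6.1) follows from Lemma 3.1.

Otherwise $b=S+r$. We claim that every circuit $V'$ of length $t_j$ on $H$ has $\Psi(V',\lambda_j)\le e^{9b}$. For $j=0$ this follows from Lemma 3.1, because $\frac43d\le2^b$ and $2\cdot51^2<e^9$.

For the induction step, cut a circuit $V'$ of length $t_{j+1}$ into $r$ blocks of length $t_j$. We have $24t_{j+1}\lambda_j\le1$ and $384t_{j+1}^2\lambda_j\le b$. So Proposition 5.1, with $k=r$, gives
$$
\Psi(V',\lambda_{j+1})\le2\cdot2^S4^re^b\bigl(2re^{9b}\bigr)^{1/2}\le2\sqrt{2r}\;4^be^{11b/2}\le e^{9b}.
$$
This proves the claim, and with it (6.1).

Next, let $a_i:=\ln\Psi(V,\lambda_{L+i})$. We have $24t_L\lambda_{L+i}\le1$ and $384t_L^2\lambda_{L+i}\le br^{-i-1}$. So Proposition 5.1, now with $k=d=1$, gives
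$$
a_{i+1}\le\ln8+br^{-i-1}+\frac{\ln2+a_i}{2r}.
$$
Starting from (6.1), induction yields $a_i\le9(br^{-i}+1)$. Hence, with $\lambda:=\lambda_{L+L'}$,
$$
\Psi(V,\lambda)\le e^{18}. \tag{6.2}
$$

So far we have not used the correctness of the algorithm. Let $\delta:=6\lambda$ and $\Pi:=\Pi(\delta,2\lambda)$, and let $Y$ be the number of windows of $\Pi$ that contain at least two keys. The keys are almost surely distinct, and collapsing any such window $I$ creates a tie. So $\|\Delta_{\{I\}}\|\ge1/3$ by (2.2). Keeping only the terms with $|A|=1$ and $j=0$ in (4.2), we find
$$
Y\le9\sum_{I\in\Pi}\|\Delta_{\{I\}}\|_2^2\le q(V).
$$
By (6.2), therefore, $\mathbf E\,Y\le e^{18}$.

On the other hand, (3.1) with $\ell=1$ gives
$$
\mathbf E\,Y=\frac{1-\delta}{3\delta}\,\mathbf P\bigl(\mathrm{Binomial}(n,\delta)\ge2\bigr)=\Omega\bigl(\min(n^2\delta,\ 1/\delta)\bigr).
$$
Since $1/\delta\ge64r^2\to\infty$, we must have $n^2\delta=O(1)$. That is, $n^2=O(1/\lambda)$.

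It remains to estimate $\lambda$. By minimality, $br^L\le rT$ and $r^{L'}\le rb$. Thus $r^{L+L'}\le r^2T\le r^2n$, and so $L+L'\le2+\sqrt{\lg n}$. Using $b\le2rS$ and $10^6<2^{20}$, we obtain
$$
\frac1\lambda\le384\,r^6\,b\,T^2\cdot10^{6(L+L')}=O\bigl(T^2S\cdot2^{27\sqrt{\lg n}}\bigr),
$$
as desired. ∎

**Remark 6.1.** The same bound holds for deciding whether two lists of $n$ keys have a key in common. Run the argument on all $2n$ keys, and let $Y$ count the windows that contain a key from each list. The order of $\mathbf E\,Y$ is unchanged.

## Appendix A. Some complex analysis

The following two lemmas are classical. In both, the functions take values in a finite-dimensional normed space, so that $\ln\|g\|$ is subharmonic.

**Lemma A.1** (Bernstein). *Let $g$ be a polynomial of degree at most $N$ with $\|g\|\le1$ on $[-1,1]$. Then $\|g(w)\|\le(2|w|+1)^N$ for all complex $w$. If $w$ is real and $1\le|w|\le1+x$, then $\|g(w)\|\le\exp(N\sqrt{2x})$.*

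*Proof.* Write $w=(y+y^{-1})/2$ with $|y|\ge1$. The function $y^{-N}g((y+y^{-1})/2)$ is analytic for $|y|\ge1$, including at infinity, and has norm at most $1$ on the unit circle. So $\|g(w)\|\le|y|^N$. In general $|y|\le2|w|+1$. In the real case $|w|=\cosh\ln|y|\ge1+\frac12(\ln|y|)^2$. ∎

**Lemma A.2.** *Let $g$ be entire, with a zero of order at least $\mu\ge0$ at the origin. Suppose that $\|g(\varphi)\|\le1$ for real $\varphi$, and that $\|g(\varphi)\|\le M$ for $|\varphi|\le1/2$, where $M\ge1$. Then, for $0<\sigma\le1/2$ and $|\varphi|\le\sigma$,*
$$
\|g(\varphi)\|\le(|\varphi|/\sigma)^\mu M^{3\sigma}.
$$

*Proof.* On the upper half of the disc $|\varphi|<1/2$, consider the bounded harmonic function
$$
h(\varphi):=\frac2\pi\arg\frac{1+2\varphi}{1-2\varphi}.
$$
It equals $0$ on the diameter and $1$ on the arc, so $\ln\|g\|\le h\ln M$. Moreover,
$$
h(\varphi)\le\frac4\pi\arctan(2|\varphi|)\le3|\varphi|.
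$$
The lower half of the disc is treated in the same way. Hence $\|g\|\le M^{3\sigma}$ on the circle $|\varphi|=\sigma$. Now apply the maximum principle to $\varphi^{-\mu}g(\varphi)$. ∎
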